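\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\title{The resistance of the half plane UIPT:\\ a strong law and Gaussian fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{R_{\mathrm{eff}}}
\newcommand{\sR}{\mathsf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\mathtt a}
\newcommand{\lb}{\mathtt b}
\newcommand{\lc}{\mathtt c}
\newcommand{\one}{\mathbf 1}
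\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\maketitle

\begin{abstract}
In the half plane uniform infinite planar triangulation, the effective resistance from the root to distance $r$, divided by $\log r$, converges almost surely to a positive constant $\kappa$. Its fluctuations are asymptotically Gaussian, with variance $2\kappa^2\log r$.

The proof combines a homogenization theorem for the Dirichlet energy with a planar gluing argument, which makes resistance additive across scales up to errors with bounded moments.
\end{abstract}

\section{Introduction}

The \textbf{half plane uniform infinite planar triangulation} (\textbf{HUIPT}) is the local limit of large triangulations of polygons, seen from a point of the boundary. Angel and Ray \cite{AR} proved that it is almost surely recurrent. Their argument uses circle packings, as do those of Benjamini and Schramm \cite{BS} and of Gurel-Gurevich and Nachmias \cite{GN} in the full plane. They remark that it points to a doubly logarithmic lower bound on the resistance, whereas the true growth is believed to be logarithmic. Here we prove that the growth is logarithmic, that it has an almost sure rate, and that it obeys a central limit theorem.

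Let $H$ be the HUIPT, with unit conductances and root vertex $\rho$. Let $\sR_r$ be the effective resistance between $\rho$ and the set of vertices at distance $r$ from it.

\begin{mainthm}\label{thm:main}
There is a constant $\sigma\in[\sqrt3,\infty)$ such that the following hold with $\kappa=6/(\pi\sigma)$.
\begin{enumerate}[label=(\alph*),nosep]
\item Almost surely, $\sR_r/\log r\to\kappa$.
\item There are deterministic numbers $m_r\sim\kappa\log r$ such that
\[
\frac{\sR_r-m_r}{\sqrt{\log r}}\xrightarrow[r\to\infty]{(d)}\cN(0,2\kappa^2).
\]
\end{enumerate}
Both statements also hold for the resistance from $\rho$ to the complement of the hull of the ball of radius $r$.
\end{mainthm}

In particular, the walk from $\rho$ reaches distance $r$ before returning with probability asymptotic to $1/(\kappa\deg(\rho)\log r)$, for almost every $H$. The constant $\sigma$ is the effective conductivity of the full plane UIPT, defined by Theorem~\ref{thm:hom}. We do not compute it, and we do not show that $m_r$ can be replaced by $\kappa\log r$ in (b).

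The closest earlier results concern the order of growth in related models. Budzinski and Leh\'ericy \cite{BL} obtained a lower bound $c\log r$ for the uniform infinite half plane \emph{map}, using a self-duality that triangulations lack. Gwynne and Miller \cite{GM} proved a polylogarithmic upper bound for the UIPT, and bounds of order $\log r$ for mated-CRT maps.

Several of our tools have precedents. Comparing a map with Liouville quantum gravity through a strong coupling of its encoding walk is the method of Gwynne, Holden and Sun \cite{GHS} and of \cite{GM}. Holden \cite{Hol} built a Poissonized coupling that is accurate on all scales at once. She combined it with the invariance principle of Gwynne, Miller and Sheffield \cite{GMSrw} to show that random walk on tree-weighted maps converges to Brownian motion, and indicated that most of her methods carry over to other maps encoded by walks. The coupling in Section~\ref{sec:energy} is a dyadic one of the same kind. Spectral convergence for critical FK--Ising maps, where the conductivity is one, appears in \cite{OAI}. Our homogenization argument does not use these results. It uses the standard cut-off technique of $\Gamma$-convergence \cite{DM}. Our use of planar duality in a half plane map follows \cite{BL}.

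\subsection{Outline of proof}

We encode $H$ by a random word. This gives an increasing sequence of blocks around the root, the $i$th of which covers $2^{i+1}$ boundary edges. Let $V(i,j)$ be the resistance between the $i$th block and the outside of the $j$th. We show three things about this array.

First, its entries at distant scales are nearly independent. Second, for fixed $\ell$ and large $i$, $V(i,i+\ell)$ is close to $1/\sigma$ times the conformal modulus of a half annulus in a quantum surface. That modulus is governed by the hitting time of a Brownian motion with drift, which is the source of both constants in Theorem~\ref{thm:main}. Third, $V(i,l)-V(i,j)-V(j,l)$ has bounded moments.

The second fact alone is not enough, since rare scales of very large resistance could dominate the total. The third fact excludes this. To prove it we view flows as gradients of functions on faces, and glue these functions by taking maxima and minima. The gluing needs cut-off functions whose energy has all moments, and these come from an $L^p$ bound on the energy density of the embedded map.

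\paragraph{Organization.}
Section~\ref{sec:back} collects the results we quote. Section~\ref{sec:blocks} constructs the blocks and proves near independence. Section~\ref{sec:energy} bounds the energy of the embedding, and Section~\ref{sec:hom} proves homogenization. Section~\ref{sec:annuli} applies both to $V$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:ext} lists open questions.

\section{Background}\label{sec:back}

Constants $c,C$ may change from line to line. The \textbf{energy} of a function $f$ on the vertices, or on the faces, of a map is the sum over edges of $(\nabla f(e))^2$. We write $|U|$ for the Lebesgue measure of a set, and $O_\P(1)$ for a tight family.

\subsection{Boltzmann triangulations and peeling}

As in \cite{AR}, triangulations may have multiple edges but no loops. The \textbf{Boltzmann triangulation} $B_p$ of a $p$-gon gives weight $2/27$ to each inner vertex. It converges locally to $H$ as $p\to\infty$ \cite{Ang}. By the enumeration formulas in \cite{AS}, its partition function is of order $9^pp^{-5/2}$, and its number of edges $\#B_p$ satisfies
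\begin{equation}\label{eq:vol}
\P(\#B_p>\lambda p^2)\le C\lambda^{-3/2},\qquad \P(\#B_p\ge cp^2)\ge c.
\end{equation}
The variables $\diam(B_p)/\sqrt p$ are tight, since $B_p$ converges to the Brownian disk \cite{AHS}. Vertex degrees in the UIPT have exponential tails \cite{AS,GN}.

\textbf{Peeling} reveals the triangle on a chosen boundary edge. In $B_p$ it leaves independent Boltzmann triangulations. In $H$, after the finite part is filled in, it leaves an independent copy of $H$. With probability $2/3$ the third vertex is new. Otherwise boundary edges are swallowed on the left or on the right. On each side, the number swallowed has mean $1/3$ and tail of order $i^{-3/2}$ (see \cite[Section 2.2]{AR}).

\subsection{Triangulations from words}\label{sec:words}

We use the bijection of Bernardi, Holden and Sun \cite[Section 2]{BHS}. A \textbf{word} is a sequence of letters $\la,\lb,\lc$. Its height process $(\hat L,\hat R)$ has increments $(1,0)$, $(0,1)$, $(-1,-1)$ at these letters. An $\la$ is \textbf{matched} to the first later $\lc$ that brings $\hat L$ back to its value before that $\la$. Matches of $\lb$'s are defined in the same way from $\hat R$.

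The map is built letter by letter, keeping a top edge, a left stack of edges and a right stack. A letter $\la$ (resp.\ $\lb$) glues a triangle to the top edge, puts one new side on the left (resp.\ right) stack, and makes the other the top edge. A letter $\lc$ removes the last edge from each stack, glues the top edge to the older one, and makes the younger one the top edge. If one stack is empty, the top edge becomes a boundary edge instead of being glued. We quote two facts.
\begin{itemize}[nosep]
\item A bi-infinite word of independent uniform letters gives the UIPT, which we denote by $T$.
\item Consider finite words in which every letter has a match, and exactly $x$ (resp.\ $y$) of the $\lc$'s have no $\la$-match (resp.\ $\lb$-match). They are in bijection with triangulations of an $(x+y+2)$-gon with two-coloured inner vertices. With $i$ inner vertices, the word has $3i+2x+2y$ letters.
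\end{itemize}
Cut a one-sided uniform word at the $\lc$'s that have no match at all. We call the pieces \textbf{beads}. They are i.i.d. By the second fact, a bead has data $(x,y)$ with probability of order $(x+y+2)^{-5/2}$, and given these it is a Boltzmann triangulation. It remains an embedded disc when the word is extended in either direction.

Triangles are indexed by the $\la$'s and $\lb$'s. Edges are indexed by the gaps between letters, edge $k$ being the top edge between letters $k$ and $k+1$. Two letters are \textbf{linked} if they are consecutive or matched. The \textbf{letters of edge} $k$ are $k$, $k+1$ and their matches, and the \textbf{letters of a vertex} are those of its edges. A vertex is \textbf{inside} an interval of letters if all its letters lie there. The following are read off from the construction.
\begin{enumerate}[label=(L\arabic*),nosep]
\item The triangles on the sides of an edge are among its letters. Each letter belongs to at most six edges. The letters of an edge, or of a vertex, are connected by links.
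\item The edges having a letter in a given link-connected set form a connected subgraph.
\item The vertices inside an interval, and their edges and faces, are determined by the word in that interval.
\end{enumerate}

\subsection{Liouville quantum gravity}

Let $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$, so that $Q-\gamma=1/\sqrt6$. Let $h$ be the $\gamma$-quantum cone in the circle average embedding \cite{DMS}, with area measure $\mu$ and circle averages $h_r(z)$. The process $h_{e^{-u}}(0)-Qu$, $u\ge0$, is a Brownian motion with drift $-(Q-\gamma)$. The process $h_{e^{u}}(0)+Qu$, $u\geq0$, has the opposite drift and is conditioned to stay positive. The lateral part of $h$ is independent and is that of a whole plane free field. Put
\[
r_b=\sup\{r: h_r(0)+Q\log r=\gamma^{-1}\log b\}.
\]
The field $h^b=h(r_b\,\cdot)+Q\log r_b-\gamma^{-1}\log b$ has the law of $h$. For $b\le1$, its restriction to the unit disc $\D$ is independent of $r_b$, and the Laplace transform of the Brownian hitting time gives
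\begin{equation}\label{eq:rb}
\E\, r_b^{2p}=b^{(\sqrt{1+24p}-1)/4}.
\end{equation}

Let $\eta$ be an independent whole plane space-filling SLE$_6$ from $\infty$ to $\infty$, parametrized by $\mu$, with $\eta(0)=0$. The image of a time interval $I$ is called a \textbf{cell}. We write $D_I=\diam\eta(I)$ and $\theta_I=D_I^2/|\eta(I)|\ge1$. Cells have null boundaries, and cells of disjoint intervals have disjoint interiors. We use the following known facts.

\begin{enumerate}[label=(Q\arabic*)]
\item \emph{Mating of trees} \cite[Theorems 1.9, 1.11]{DMS}. The boundary length process $Z=(L,R)$ is a two-sided Brownian motion with correlation $1/2$. We choose the unit of length so that $\Var L_1=2$. It determines $(h,\eta)$ up to rotation. Its increments on $I$ are determined by $\eta|_I$ and by $h$ near $\eta(I)$. The decorated surface is invariant in law under time shifts. Call $s<t$ \textbf{identified} if $L_s=L_t=\min_{[s,t]}L$, or the same holds for $R$. Then $\eta(s)=\eta(t)$ exactly when $s$ and $t$ are joined by a finite chain of identifications.

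\item \emph{The future} \cite{DMS}. The set $\eta([0,\infty))$ is a chain of closed Jordan domains, also called beads, which $\eta$ fills in order. Its left and right boundaries are traced at the running minima of $L$ and $R$. If $\tau_y$ is the hitting time of $-y$ by $R$, then $\mathsf p(y)=\eta(\tau_y)$ is the point at quantum length $y$ along the right boundary. The right boundary lengths of the beads are the jumps of a $1/2$-stable subordinator. Given their boundary lengths, the beads are quantum disks. As a decorated surface, the future is a function of $Z|_{[0,\infty)}$. The same description holds after a stopping time, by approximating it from above with dyadic ones.

\item \emph{The curve.} The law of $\eta$, up to parametrization, is invariant under similarities. For every $A$, with probability $1-O(\delta^A)$, each segment of $\eta$ in $\D$ of diameter at least $1/4$ contains a disc of radius $\delta$ \cite[Proposition 3.4, Remark 3.9]{GHM}. The segments of $\eta$ in an open set are determined by an auxiliary free field in any neighbourhood of that set \cite[Section 2]{GMS}. In particular the germ of $\eta$ at a fixed point generates a trivial $\sigma$-field.

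\item \emph{The measures.} The following are standard consequences of the moment bounds and the Girsanov formula for multiplicative chaos \cite{DS,RV}, applied to the fields of \cite[Section 4]{DMS}.
\begin{enumerate}[label=(\alph*),nosep]
\item Discs $B\subset\D$ of radius $\delta$ satisfy $\E\mu(B)^{-k}\le C_k\delta^{-C_k}$ for all $k$. With probability $1-O(\delta^c)$ they all have mass at most $\delta^c$.
\item A quantum disk of unit perimeter has a parametrization by $\D$ in which, with probability $1-O(\delta^c)$, all boundary arcs of Euclidean length $\delta$ have quantum length at most $\delta^c$, and $\frac12\D$ has mass at least $\delta$.
\item Near a boundary point sampled from quantum length, the field is absolutely continuous with respect to a free boundary field plus $\gamma\log(1/|\cdot|)$. For that field, $[0,e^{-t}]$ has quantum length $\exp(-t/3+\gamma B_{2t}/2+O_\P(1))$, where $B$ is a standard Brownian motion.
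\end{enumerate}
\end{enumerate}

The circle average embedding centred at $z$ differs from the original one by the scale factor $\varrho(z)=\sup\{r:h_r(z)+Q\log r=0\}$. Let $\Xi$ be the maximum of $1$, $D_{[-1,1]}$ and $\sup_{|t|\le1}\varrho(\eta(t))$.

\begin{lemma}\label{lem:basic}
Let $A,\zeta,C_1>0$.
\begin{enumerate}[label=(\roman*),nosep]
\item With probability $1-O(\eps^A)$, each segment of $\eta$ in $\D$ of diameter $r\ge\eps$ contains a disc of radius $\eps^\zeta r$.
\item $\P(\eta([-s,s])\not\subset\D)=O(s^A)$.
\item For some $C_2$, with probability $1-O(\eps)$, all segments in $\D$ of duration $\eps^{C_2}$ have diameter at most $\eps^{C_1}$.
\item $\P(\Xi>t)=O(t^{-c})$, and $\theta_{[0,1]}$ has all moments.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is (Q3) with a union bound over dyadic scales and positions. Parts (ii) and (iii) follow by combining it with the negative moments in (Q4a). For (ii), take discs of radius $s^{1/(2+C_k)}$ with $k$ large.

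Except with probability $O(t^{-c})$, we have $h_r(0)+Q\log r\ge c\log r$ for all $r\ge t$. With (ii) and scaling, this gives a polynomial tail for $D_{[-1,1]}$. The supremum of the lateral circle averages over $|z|\le r/2$ and $r\in[2^k,2^{k+1}]$ has a Gaussian tail, uniformly in $k$. This gives the tail of $\Xi$. Finally $D_{[0,1]}\in[1/t,t]$ except with probability $O(t^{-c})$, by (Q4a). Applying (i) in the disc of radius $t$, with $\zeta$ arbitrarily small, bounds the moments of $\theta_{[0,1]}$.
\end{proof}

\section{Block decomposition}\label{sec:blocks}

Let $(\omega_x)_{x\in\Z}$ be independent uniform words, each stopped when $\hat R$ first reaches $-1$, and concatenate them. The \textbf{block} $\Lambda_m$ is the set of letters of the $\omega_x$ with $-\lfloor m\rfloor\le x<\lfloor m\rfloor$. It is empty for $m<1$. The last letter of $\omega_x$ is a $\lc$ with no $\lb$-match, so it creates a boundary edge $e_x$. We write $v_x,v_{x+1}$ for its endpoints, and $\rho=v_0$.

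\begin{lemma}\label{lem:range}
Let $1\le k\le m$. With probability at least $1-C(k/m)^c$, no link joins $\Lambda_k$ to the complement of $\Lambda_m$, and $\Lambda_k$ lies in a single bead of the word started at $\omega_{-m}$, of perimeter at most $m^2/k$.
\end{lemma}

\begin{proof}
Matches of $\lb$'s stay within one $\omega_x$, so only $\hat L$ matters. Let $j=\lceil\sqrt{km}\rceil$. By diffusive scaling, the oscillation of $\hat L$ on $\Lambda_k$ is less than $j$ with the required probability.

Let $S_i$ be the change of $\hat L$ over the $ij$ words following $\Lambda_k$. The invariance principle gives $\P(S_i<-ij)\ge c$, uniformly in $i$ and $j$. By the Sparre Andersen identity for the walk $S_i+ij$, the probability that this walk is non-negative for $q$ steps is at most $Cq^{-c}$. The same holds going backwards from $\Lambda_k$. Thus, with the required probability, $\hat L$ falls below its minimum over $\Lambda_k$ on both sides within $\Lambda_m$. Then all matches of letters of $\Lambda_k$ are in $\Lambda_m$, and $\Lambda_k$ lies in one bead.

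The perimeter of a bead, and the number of $e_x$ that it covers, both have tails of order $u^{-1/2}$. So $O(\sqrt m)$ beads are needed on average to get from $e_{-m}$ to $e_0$. The probability that one of them has perimeter above $m^2/k$ is $O(\sqrt{k/m})$.
\end{proof}

As $m\to\infty$, the beads containing $e_0$ increase and exhaust the word. Given the boundary data of all beads, each is a Boltzmann triangulation with a prescribed root edge, and their perimeters tend to infinity. Their union therefore has the law of the HUIPT, and we take it to be $H$.

For integers $0\le i\le j$, the \textbf{annulus} $\cA(i,j)$ is the set of edges all of whose letters lie in $\Lambda_{2^j}\setminus\Lambda_{2^i}$. Let $V(i,j)$ be the resistance from $\rho$ to infinity when all other edges have resistance zero. By (L2), this is the resistance between the vertices having a letter in $\Lambda_{2^i}$, which we call the \textbf{source}, and the vertices not inside $\Lambda_{2^j}$, the \textbf{sink}.

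Put an outer face behind each boundary edge $e_x$, and call it $e_x$ too. The gradient of a function $\psi$ on faces, turned by a right angle, is a flow. Its divergence is $\psi(e_x)-\psi(e_{x-1})$ at $v_x$, and zero at inner vertices. Every flow without divergence at inner vertices arises in this way. Thomson's principle gives
\begin{equation}\label{eq:stream}
V(i,j)=\min\Big\{\sum_{e\in\cA(i,j)}(\nabla\psi(e))^2:\ \psi(e_x)=\one_{\{x\ge0\}}\text{ for all }x\Big\},
\end{equation}
and we may take $0\le\psi\le1$. In particular $V(i,l)\ge V(i,j)+V(j,l)$.

\begin{lemma}\label{lem:mix}
If $E$ is determined by $(V(a,b))_{b\le i}$ and $E'$ by $(V(a,b))_{a\ge i+g}$, then $|\P(E\cap E')-\P(E)\P(E')|\le C2^{-cg}$.
\end{lemma}

\begin{proof}
The event $E$ depends only on $\Lambda_{2^i}$. Run the word in continuous time, with an independent Poisson process for each letter. Build a second copy as follows. Keep everything before $\Lambda_{2^i}$, and resample this block. After it, use the same $\lb$'s and $\lc$'s, and use independent $\la$'s until the two processes $\hat L$ meet. From then on use the same $\la$'s. The new word has the right law and is independent of $E$.

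After the block, the difference of the two heights is a simple random walk, started at a distance of order $2^i$ with a polynomial tail. So it hits $0$ before the end of $\Lambda_{2^{i+g/2}}$, except with probability $C2^{-cg}$. In that case the words agree outside this block, and have the same increment of $\hat L$ across it. By Lemma~\ref{lem:range} we may also assume that, in both words, no link joins this block to the complement of $\Lambda_{2^{i+g}}$. Then the links with an end outside $\Lambda_{2^{i+g}}$ agree. By \eqref{eq:stream}, so do all $V(a,b)$ with $a\ge i+g$.
\end{proof}

\section{Bounding energies: the dyadic coupling}\label{sec:energy}

Let $n$ be a power of two. A \textbf{Poisson word} of intensity $n$ consists of three independent Poisson processes of rate $n$ on $\R$, one for each letter. It encodes a copy of $T$. We identify letters with their times. We call $[-1,1]$ the \textbf{window}, and say that a dyadic subinterval has \textbf{level} $j$ if its length is $2^j/n$.

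A family of variables indexed by the intervals of level $j$ is \textbf{subpolynomial} if its $L^p$ norms are at most $C_{p,\zeta}2^{\zeta j}$ for all $p,\zeta>0$, uniformly in all other parameters. The maximum of $2^{Cj}$ variables with uniformly bounded moments of each order is subpolynomial, and so is a product of subpolynomial variables.

Write $L=W^{\la}-W^{\lc}$ and $R=W^{\lb}-W^{\lc}$, with three independent standard Brownian motions whose sum is independent of $(h,\eta)$. From each $W$ we build a Poisson process $N^m$ by the scheme of Koml\'os, Major and Tusn\'ady \cite{KMT}. On each interval $J$ of level $m$, let $N^m(J)$ be the quantile transform of the increment $W(J)$. Having defined $N^m(J)$, let the number of points in the left half $J'$ be the $\mathrm{Bin}(N^m(J),1/2)$ quantile transform of the standard Gaussian
\[
\xi_J=|J|^{-1/2}\big(W(J')-W(J\setminus J')\big),
\]
and continue through all finer scales. The word we use is the one with $m$ the level of the window. We do the same on each interval $[2k-1,2k+1]$. Let $\Delta_J$ be the supremum over $s<t$ in $J$, and over the three letters, of
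\[
\big|N^m([s,t])-n(t-s)-\sqrt n\,(W_t-W_s)\big|.
\]

\begin{lemma}\label{lem:kmt}
Let $J$ have level $j$, with $0\le j\le m$. Then $\Delta_J$ is subpolynomial, and $\P(N^m\ne N^{m+1}\text{ on }J)\le C2^{j-m}$.
\end{lemma}

\begin{proof}
Put $\delta_J=N^m(J)-n|J|-\sqrt nW(J)$. At level $m$ it has bounded moments, by the quantile inequality for the Poisson law \cite{KMT,MZ}. Tusn\'ady's inequality \cite{MZ} gives, for either half $J'$ of $J$,
\[
|\delta_{J'}|\le\tfrac12|\delta_J|+1+\tfrac18\xi_J^2+\tfrac12|\xi_J|\,\big|\sqrt{N^m(J)}-\sqrt{n|J|}\big|.
\]
So $\|\delta_{J'}\|_p\le\frac12\|\delta_J\|_p+C_p$, and the $\delta_J$ have bounded moments at all levels $j\geq0$. Decomposing $[s,t]$ dyadically gives the first claim.

On an interval of level $m$, the counts $N^m$ and $N^{m+1}$ differ by some $d$ of bounded mean. Adding a point to an interval adds a point to exactly one of its halves. So the two processes differ on at most $|d|$ subintervals of level $j$. By symmetry, each subinterval is equally likely to be affected.
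\end{proof}

The next estimate says that weighting a cell by its Euclidean size changes probabilities only mildly.

\begin{lemma}\label{lem:key}
Let $0<s\le S\le2$. Let $X\ge0$ be a function of the increments of the $W$'s on $[-S,S]$, and of $\eta|_{[-S,S]}$ modulo similarities. Then
\[
\E\big[(D_{[0,s]}\wedge1)^2X\big]\le Cs\,(S/s)^{1/7}\|X\|_{10/3}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma_S$ be the smallest $b\in\{S,2S,4S,\dots\}$ with $\eta([-S,S])\subset r_b\D$. By Lemma~\ref{lem:basic}(ii) and scaling, $\P(\Sigma_S\ge2^iS)\le C_A2^{-Ai}$ for every $A$. By \eqref{eq:rb}, $\E r_b^2=b$ and $\|r_b^2\|_{35/24}=b^{6/7}$ for $b\le1$. Take $p=29/20$, so that $p<35/24$ and $1/p+3/10<1$. Splitting according to $\Sigma_s$ and using H\"older's inequality gives
\begin{equation}\label{eq:Dp}
\|(D_{[0,s]}\wedge1)^2\|_p\le Cs^{6/7}.
\end{equation}

Let $b=2^iS\le1$ and $D'=D_{[0,s]}/r_b$. The variable $D'^2X\one_{\{\Sigma_S=b\}}$ is determined by $h^b|_\D$, the unparametrized curve $\eta/r_b$ and the sum of the $W$'s. It is therefore independent of $r_b$. Moreover $D'$ has the law of $D_{[0,s/b]}$, and $D'\le2$ when $\Sigma_S=b$. By \eqref{eq:Dp} and H\"older's inequality,
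\[
\E\big[D_{[0,s]}^2X;\Sigma_S=b\big]=b\,\E\big[D'^2X;\Sigma_S=b\big]\le Cb\,(s/b)^{6/7}2^{-i}\|X\|_{10/3}.
\]
These bounds sum to the claimed one. In the same way, the event $\Sigma_S>1$ contributes at most $Cs^{6/7}S\|X\|_{10/3}$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $J$ have level $j$, and let $I$ range over its subintervals of level $i$, where $0\le i\le j$. Let $X_I\ge0$ be a function of the word on $J$, the increments of the $W$'s on $J$, and $\eta|_J$ modulo similarities. Let $X_I^m$ be the same function computed with $N^m$. Then
\[
\E\Big[\Xi^{-2}\sum_ID_I^2X_I\Big]\le C|J|\,2^{(j-i)/7}\max_{m\ge j}\Big\|2^{i-j}\sum_I(X_I^m)^{10/3}\Big\|_2^{3/10}.
\]
\end{lemma}

\begin{proof}
For $m>j$ let $E_m$ be the event that $N^m\ne N^{m-1}$ on $J$, and let $E_j$ be the sure event. Then $X_I\le\sum_mX_I^m\one_{E_m}$, and the $m$th term depends only on the ancestor of $J$ at level $m$. Shift time to the left end of $I$, and pass to the circle average embedding there. The ratio $D_I/\Xi$ is at most $1$ and at most the new diameter. By Lemma~\ref{lem:key} and concavity, the $m$th terms contribute at most
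\[
C|J|\,2^{(m-i)/7}\Big(\E\Big[\one_{E_m}2^{i-j}\sum_I(X_I^m)^{10/3}\Big]\Big)^{3/10}.
\]
Cauchy--Schwarz and Lemma~\ref{lem:kmt} give a factor $2^{-3(m-j)/20}$. Since $3/20>1/7$, the sum over $m$ converges.
\end{proof}

We now cover links by chains of cells. The \textbf{trace} of a link between consecutive letters $s<t$ is $[s,t]$. If $s$ is an $\la$ matched to $t$, the trace is the set of $r\in[s,t]$ at which $L_r$ is the minimum of $L$ over $[s,r]$ or over $[r,t]$. For a $\lb$ we use $R$. The ends of each gap in a trace are identified, so the trace has connected image under $\eta$. For a link $\lambda$ in the window, let $\cC(\lambda)$ be the set of level $0$ intervals that meet its trace.

An edge is \textbf{inside} an interval if both its endpoints are. For an edge $e$ inside the window, let $S(e)$ be the set of letters of its endpoints, and put $\ell(e)=\diam\eta(S(e))$. Let $\cC(e)$ be the union of the $\cC(\lambda)$ over links within $S(e)$. The level of a link or edge is the least level $j\geq0$ of a dyadic interval containing its two letters, or $S(e)$, respectively. For $I$ of level $0$, let $X_{I,j}$ be the sum of $\#\cC(o)$ over all links and edges $o$ of level $j$ with $I\in\cC(o)$. Put
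\[
Y_j=\sum_IX_{I,j}\,\theta_I\one_{\eta(I)},\qquad Y=\sum_jY_j.
\]
By Cauchy--Schwarz, for any set $F$ of edges of level $j$,
\begin{equation}\label{eq:cover}
\sum_{e\in F}\ell(e)^2\le\int_UY_j,\qquad U=\bigcup_{e\in F}\ \bigcup_{I\in\cC(e)}\eta(I).
\end{equation}

\begin{prop}\label{prop:Y}
For every $p\ge1$, $\E[\Xi^{-2}\int Y_j^p]\le C_p2^{-j/200}$, uniformly in $n$. Hence $\E[\Xi^{-2}\int Y^p]\le C_p$. Moreover $\max_e\sum_{I\in\cC(e)}D_I\to0$ in probability as $n\to\infty$.
\end{prop}

\begin{proof}
Fix $J$ of level $j$, and use any $N^m$ with $m\ge j$. We bound the links and edges of level $j$ in $J$. Here heights are measured in the units of the word. The largest degree of a vertex inside $J$, the largest gap between letters in units of $1/n$, and the largest number of letters in a level $0$ interval are all subpolynomial.

\emph{Each $\#\cC(o)$ is subpolynomial.} Let $s$ be an $\la$ matched to $t$. On $[s,t]$, the process $\sqrt nL$ stays above its values at $s$ and $t$ minus $C(\Delta_J+1)$. So the trace consists of running minima, from $s$ forwards and from $t$ backwards, over a range of heights $C(\Delta_J+1)$. Fix a starting point on the level $0$ grid and a unit range of heights. By the strong Markov property, the number of level $0$ intervals containing a running minimum in that range has a geometric tail. Maximizing over starting points and ranges proves the claim for links, the case of consecutive letters being clear. For edges, multiply by the degree bound.

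\emph{Each $I$ lies in subpolynomially many $\cC(o)$.} Suppose the trace of the link above meets $I$. Then either $s\in I$, or $s$ is still unmatched at the start of $I$, at a height within a subpolynomial amount of the current one. Unmatched $\la$'s have distinct heights. This bounds the number of links, and each link lies in subpolynomially many $S(e)$.

\emph{There are few objects.} For $j\geq1$, each $o$ involves a link across the midpoint of $J$. The number of such links is at most one plus the oscillations of $\hat L$ and $\hat R$ on $J$, which is $2^{j/2}$ times a subpolynomial variable. For $j=0$ the number of objects has bounded moments.

Thus $\max_IX_{I,j}$ is subpolynomial, and so is $2^{-j/2}\#\{I\subset J:X_{I,j}\ne0\}$. By Lemma~\ref{lem:basic}(iv), so is $\max_I\theta_I$. Apply Lemma~\ref{lem:block} with $i=0$ and $X_I=X_{I,j}^p\theta_I^{p-1}$. The bound is $C|J|2^{j/7-3j/20+\zeta j}$, and $3/20-1/7=1/140$. Summing over $J$ proves the first claim, and Minkowski's inequality gives the second. For the last, $\max_ID_I\le n^{-c}$ with probability tending to one, by Lemma~\ref{lem:basic}(ii), (iii) and scaling.
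\end{proof}

\section{Homogenization}\label{sec:hom}

Let $O$ be the interior of $\eta([-1,1])$. Place each vertex $v$ inside the window at the point $\varphi(v)=\eta(t)$, where $t$ is its first letter. The \textbf{energy measure} of a function $f$ puts mass $(\nabla f(e))^2$ at the position of an endpoint of $e$, for each edge $e$ inside the window. We write $f_n\to u$ on $U$ if $f_n-u\circ\varphi\to0$ uniformly on the vertices placed in each compact subset of $U$. Squares have sides parallel to the axes.

\begin{thm}\label{thm:hom}
There is a constant $\sigma\in[\sqrt3,\infty)$ with the following property. Every sequence of intensities $n\to\infty$ has a subsequence along which the Poisson words can be coupled with $(h,\eta)$ so that, almost surely, $(\hat L,\hat R)/\sqrt n\to Z$ locally uniformly and the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item We have $\max_e\ell(e)\to0$. For compact $K\subset O$, every vertex with a letter in $\eta^{-1}(K)$ is inside the window for large $n$.
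\item For smooth $u$, there are $f_n\to u$ on $\mathbb C$ whose energy measures converge weakly to $\sigma|\nabla u|^2\one_O\,dz$.
\item If $U\subset O$ is open, $u$ is continuous and $f_n\to u$ on $U$, then the lower limit of the energy of $f_n$ in $U$ is at least $\sigma\int_U|\nabla u|^2$. The integral is infinite if $u\notin H^1_{\mathrm{loc}}(U)$.
\item Suppose the $f_n$ are uniformly bounded, have bounded energy in $U$, and obey the maximum and minimum principles in all squares of $U$ below a fixed size. Then a subsequence converges on $U$ to a continuous function.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Step 1: subsequential limits.}
For a time interval $J$, let $\cE_J(f)$ be the energy of $f$ on the edges inside $J$. For $g\in C(J)$ and $\lambda\in\mathbb N$, set
\[
\Phi_n^\lambda(g,J)=\inf_f\big\{\cE_J(f)+\lambda\max|f(v)-g(t)|\big\},
\]
where the maximum is over vertices $v$ inside $J$ and their letters $t$. This depends only on the word in $J$. It is $\lambda$-Lipschitz in $g$ and vanishes at $0$, so these functionals are tight for pointwise convergence.

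Use the coupling of Section~\ref{sec:energy}. Along a subsequence, the following converge jointly in law: the pair $(h,\eta)$, the rescaled heights, the functionals $\Phi_n^\lambda(\cdot,J)$ for all $\lambda$ and dyadic $J$, and the measures $w_n$ giving mass $\ell(e)^2$ to the position of each edge. By \eqref{eq:cover} and Proposition~\ref{prop:Y}, the limit $w$ has a density in $L^2$. We pass to a Skorokhod representation. The copies of $\eta$ then converge uniformly, so positions may be computed with the limiting curve, with an error tending to zero.

The first part of (i) is in Proposition~\ref{prop:Y}. For the second, start at the given letter and follow links through the letters of the vertex. By the bounds on degrees and links, we move by $o(1)$ in the plane until a link leaves the window. A link can leave only from a point near $\partial O$, by convergence of the heights and (Q1). Passing to a further subsequence makes these statements almost sure.

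Let $F(g,J)=\sup_\lambda\lim_n\Phi_n^\lambda(g,J)$. This is the least value of $\liminf\cE_J(f_n)$ over sequences $f_n$ converging uniformly to $g$, and it is attained as a limit. It is a lower semicontinuous quadratic form in $g$. Write $F(u,J)$ for $F(u\circ\eta,J)$. Taking $f_n=u\circ\varphi$ shows that
\begin{equation}\label{eq:Fup}
F(u,J)\le\mathrm{Lip}(u|_{\eta(J)})^2\,w(\eta(J)).
\end{equation}

For smooth $u$, $F(u,\cdot)$ is additive over finite partitions into intervals. One inequality is clear. For the other, take optimal functions $f$ on the pieces. Let $\Gamma$ be the union of the boundaries of their cells, and let $d=(\dist(\varphi,\Gamma)-\delta)_+$. Replace $f$ by the median of
\begin{equation}\label{eq:clamp}
f,\qquad u\circ\varphi-d,\qquad u\circ\varphi+d.
\end{equation}
For large $n$, this equals $u\circ\varphi$ within distance $\delta$ of $\Gamma$, so the pieces fit together. It equals $f$ beyond distance $2\delta$. Its gradient on $e$ is at most $\max(|\nabla f(e)|,C\ell(e))$. The additional energy is therefore at most $C$ times the $w$-mass of the $3\delta$-neighbourhood of $\Gamma$. This vanishes as $\delta\to0$, because $\Gamma$ is null.

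For $p\in\R^2$ let $q_J(p)=F(\langle p,\cdot\rangle,J)$. This is quadratic in $p$, additive in $J$, and bounded by \eqref{eq:Fup}. By Radon--Nikodym, $q_J(p)=\int_{\eta(J)}\langle Mp,p\rangle$ for an integrable matrix field $M$. On a small cell, a smooth $u$ is affine up to a function with small Lipschitz constant. Additivity, \eqref{eq:Fup} and the triangle inequality for $\sqrt F$ then give
\begin{equation}\label{eq:rep}
F(u,J)=\int_{\eta(J)}\langle M\nabla u,\nabla u\rangle.
\end{equation}
Any fixed subinterval of the window can be added to the dyadic ones in this argument, without changing $M$.

\medskip
\textbf{Step 2: $M$ is a deterministic multiple of the identity.}
Consider the pairs formed by the increments of $Z$ on $J$ and the limit functionals on $J$. They are independent for disjoint intervals, and their law depends only on $|J|$, because this is true of the words. By (Q1), the $q_J(p)$ for disjoint $J$ are conditionally independent given $(h,\eta)$.

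Subdividing $J$ writes $q_J(p)$ as a sum of conditionally independent non-negative terms whose maximum tends to zero. Such a variable is conditionally constant. Indeed, truncating the terms at $\delta$ leaves the sum unchanged with probability tending to one, and makes its variance at most $\delta$ times its mean. So $q_J(p)$ equals its conditional mean. The conditional law of the functionals on $J$ depends only on the increments of $Z$ there. Hence there are deterministic functions $\Psi_s$ with
\[
q_{[t,t+s]}(p)=\Psi_s\big(Z_{t+\cdot}-Z_t,\ \langle p,\eta(t+\cdot)-\eta(t)\rangle\big)
\]
almost surely for each $t$, both paths being restricted to $[0,s]$.

Let $t_z$ be the time at which $\eta$ visits $z$. Differentiation of measures on the time axis gives, for almost every $z\in O$,
\[
\langle M(z)p,p\rangle=\lim_{k\to\infty}2^{k}\int_{t_z-2^{-k}}^{t_z}\frac{q_{[t,t+2^{-k}]}(p)}{|\eta([t,t+2^{-k}])|}\,dt.
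\]
So $M(z)$ is a function of the germ of $(h,\eta)$ at $z$, and this function commutes with translations and rotations. For $|z|\notin\{0,1\}$, the law of $h$ near $z$ is absolutely continuous with respect to that of a zero boundary free field in a disc centred at $z$. That field has a trivial germ at $z$, and so does the independent curve $\eta$, by (Q3). Thus $M$ is a constant matrix. By rotation invariance, $M=\sigma\,\mathrm{Id}$ with $0\le\sigma<\infty$.

The joint limit law of $Z$ and the functionals depends only on the law of the word. So the conclusion holds along this subsequence for \emph{every} coupling in which the rescaled heights approach $Z$.

\medskip
\textbf{Step 3: $\sigma$ does not depend on the subsequence.}
Let two subsequences give $\sigma$ and $\sigma'$. We show that $\sigma'\le\sigma$. Take $n_0$ from the first and $n\gg n_0$ from the second, with the coupling of Section~\ref{sec:energy}. Partition the window into intervals $J$ of length $2n_0/n$. After rescaling, each is a window of intensity $n_0$. Fix $j_0\in\mathbb N$ and $\eps,\delta>0$. A level $j_0$ subinterval of $J$ is \emph{marked} if its cell comes within $2\delta D_J$ of $\partial\eta(J)$. Call $J$ \emph{good} if
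\begin{itemize}[nosep]
\item some complex-valued $f$ on the vertices inside $J$ satisfies $|f-\varphi|\le\delta D_J$ and $\cE_J(f)\le(2\sigma+\eps)|\eta(J)|$;
\item the cells of the marked subintervals have total area at most $\eps|\eta(J)|$.
\end{itemize}
This event is invariant under similarities. Choosing $\delta$ small and then $n_0$ large makes its probability as close to one as we like. This is uniform in $J$, $n$ and the choice of $N^m$, by Lemma~\ref{lem:kmt} and the last remark of Step 2. By Lemma~\ref{lem:block} with $i=j$, the sum of $D_J^2$ over bad $J$ is then small in probability, uniformly in $n$.

Apply \eqref{eq:clamp} to each coordinate, with $u(z)=z$. Now take $d(v)=\dist(\varphi(v),\partial\eta(J))$ if $v$ is inside a good $J$, and $d(v)=0$ otherwise. We have $|\nabla d(e)|\le\ell(e)$ on every edge. For an edge that is not inside any $J$, this is because $S(e)$ has letters in two different intervals. The resulting function $\tilde f$ converges to the identity as $n\to\infty$.

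On an edge inside a good $J$, $\tilde f$ agrees with $f$ unless an endpoint is within $\delta D_J$ of $\partial\eta(J)$. On any edge, its squared gradient exceeds that of $f$ (taken to be zero off the good intervals) by at most $C\ell(e)^2$. Let $U$ be the union of the bad cells and the marked cells. By \eqref{eq:cover}, the energy of $\tilde f$ is at most
\[
(2\sigma+\eps)|O|+C\sum_{j>j_0}\int Y_j+C|U|^{1/2}\|Y\|_2 .
\]
By Proposition~\ref{prop:Y}, the last two terms are small in probability, uniformly in $n$, if we choose $j_0,\eps,\delta,n_0$ in this order. The lower limit of the energy is at least $2\sigma'|O|$. So $\sigma'\le\sigma$.

Part (ii) now follows. An optimal sequence for the window is also optimal for each dyadic $J$, by additivity, and \eqref{eq:rep} identifies the limiting measure.

\medskip
\textbf{Step 4: cycles around squares.}
Use (ii) to choose new positions $\tilde\varphi$, converging to the identity, whose energy measure tends to $2\sigma\,dz$. Let $S_r$ be the open square of half side $r$ about a point $z$, with $\overline{S_{3r_0}}\subset O$. Given $\eps>0$, we claim that for large $n$ and all $r\in[2\eps,r_0]$ there is a cycle $\Gamma_r$ of triangles such that:
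\begin{itemize}[nosep]
\item each edge it crosses has exactly one endpoint placed in $S_r$ by $\tilde\varphi$;
\item it encloses all vertices placed in $S_{r-\eps}$, and only vertices placed in $S_{r+\eps}$;
\item it passes within $C\eps$ of each point of $\partial S_r$.
\end{itemize}

To see this, partition a long time interval into dyadic intervals whose cells have diameter less than $\eps/4$. If two of them contain identified times, then almost surely a link joins them for all large $n$. By (Q1), the cells meeting a connected set are therefore connected by links. By (L2) and (i), the vertices placed in $S_{r-\eps}$ lie in one component $U$ of the subgraph placed in $S_r$. Likewise all vertices not placed in $S_{r+\eps}$ lie in the infinite component of $T\setminus U$. That component and its complement are both connected, so the edges between them are dual to a cycle, which we take as $\Gamma_r$. Near each point of $\partial S_r$ there is a path of small diameter from an enclosed vertex to one that is not enclosed. This gives the third property.

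A triangle $\mathsf t$ lies on $\Gamma_r$ only for $r$ in an interval of length $\diam\tilde\varphi(\mathsf t)$. We draw three conclusions.

\emph{The bound $\sigma\ge\sqrt3$.} Join the points where the straight edges crossed by $\Gamma_r$ meet $\partial S_r$. This gives a closed polygon of length at least $8r-o(1)$. If $\tilde\varphi(\mathsf t)$ avoids the diagonals of the square, the length it contributes integrates over $r$ to at most its area. The other triangles contribute $o(1)$ in total, since the diagonals are null for the limiting energy measure. So the triangles meeting $S_{r_0}$ have total area at least $|S_{r_0}|-o(1)$. A triangle with sides $a,b,c$ has area at most $(a^2+b^2+c^2)/(4\sqrt3)$, and each edge is in two triangles. Hence $1\le\sigma/\sqrt3$.

\emph{Part (iv).} Integrate $\osc(f_n;\Gamma_r)\le\sum_{\mathsf t\in\Gamma_r}\osc(f_n;\mathsf t)$ against $dr/r$ over $[\delta,\sqrt\delta]$. By Cauchy--Schwarz, the integral is at most $C\sqrt{\log(1/\delta)}$ for large $n$. So on some $\Gamma_r$ the oscillation is at most $C/\sqrt{\log(1/\delta)}$. The maximum and minimum principles give the same bound in $S_{\delta/2}$, and Arzel\`a--Ascoli applies.

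\emph{Part (iii).} Let $\nu$ be a finite subsequential limit of the energy measures of $f_n$ in $U$. The same estimate gives
\[
\int_s^{2s}\osc(u;\partial S_r)\,dr\le Cs\sqrt{\nu(S_{3s})}.
\]
Let $k_s$ be a mollifier at scale $s$ that depends only on the sup norm, and whose gradient vanishes unless that norm is in $[s,2s]$. Its gradient has mean zero on the boundary of each centred square. Thus $|\nabla(u*k_s)(z)|^2\le Cs^{-2}\nu(S_{3s})$. Integrating over $z$ shows that $u\in H^1_{\mathrm{loc}}(U)$.

Let $\eta(J)\subset U$. By mollification and lower semicontinuity, $F(v,J)\le\sigma\int_{\eta(J)}|\nabla v|^2$ for every continuous $v\in H^1_{\mathrm{loc}}(U)$. Apply this to $v=u-u*k$, with $k$ a smooth mollifier. The triangle inequality for $\sqrt F$ then shows that \eqref{eq:rep} holds for $u$. Exhausting $U$ by such cells proves (iii).
\end{proof}

\section{The resistance of annuli}\label{sec:annuli}

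To transfer estimates to $H$, fix a length $b$ with $b\sqrt n$ an integer. Take the word of $H$ from $\omega_{-b\sqrt n}$ onwards to be the Poisson word after time $0$. The edge $e_x$ then corresponds to the point $\mathsf p(b+x/\sqrt n)$. Let $D$ be the open bead of $\eta([0,\infty))$ with $\mathsf p(b)$ on its boundary, and let
\[
J(y)=[\tau_{b-y},\tau_{b+y}],\qquad K_y=\eta(J(y)).
\]

\subsection{Cut-off functions and gluing}

\begin{prop}\label{prop:cut}
For every $A$ there is $C$ such that the following holds for all $m=2^i\geq1$ and $t\ge2$. With probability at least $1-Ct^{-A}$, there is a function $\chi$ from the faces of $H$ to $[0,1]$, of energy at most $Ct$, such that
\begin{itemize}[nosep]
\item $\chi=1$ on $e_x$ for $|x|\le m$, and on the triangles of $\Lambda_{mt^{-C}}$;
\item $\chi=0$ on $e_x$ for $|x|\ge2m$, and on the triangles outside $\Lambda_{mt^C}$.
\end{itemize}
\end{prop}

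\begin{proof}
If $t\ge3m$, take the indicator of the outer faces $e_x$ with $|x|\le m$. So assume $t<3m$. Let $\eps$ be a power of two of order $t^{-A_1}$, with $A_1$ large. An event is \emph{likely} if it fails with probability $O(\eps^c)$, with $c$ absolute. For $A_1$ large this is $O(t^{-A})$. Exponents $C$ in powers of $\eps$ are also absolute.

Use the coupling of Section~\ref{sec:energy} with $n=(m/\eps^2)^2$ and $b=\eps$. Thus $m$ boundary edges correspond to quantum length $\eps^2$. As $n$ and $1/\eps$ are bounded by powers of $m$, Lemma~\ref{lem:kmt} shows that $\Delta_{[-1,1]}\le m^{1/4}$ is likely. By (Q2), Brownian scaling, Lemma~\ref{lem:basic} and Proposition~\ref{prop:Y}, the following are likely too.
\begin{itemize}[nosep]
\item The boundary of $D$ contains $\mathsf p([b-2\eps^2,b+2\eps^2])$ and has length at most $1$. The bead $D$ is filled before time $\eps$, and $\eta([0,2\eps])\subset\D$.
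\item All links from $[0,\eps]$ in $T$ end in the window. The letters in $[0,\eps]$ belong to $\Lambda_{m\eps^{-2}}$.
\item For a fixed large $p$, $\|Y\|_p\le\eps^{-3/p}$.
\end{itemize}

\emph{A function on the bead.} Define two arcs of $\partial D$ by
\[
\beta=\mathsf p\big([b-\tfrac54\eps^2,b+\tfrac54\eps^2]\big),\qquad
\alpha=\partial D\setminus\mathsf p\big((b-\tfrac74\eps^2,b+\tfrac74\eps^2)\big).
\]
Let $G:\D\to D$ be the parametrization in (Q4b). It is likely that the four endpoints of the arcs have preimages at mutual distances at least $\eps^C$, and that $G(\frac12\D)$ has mass at least $\eps^5$. By (Q4a) and Koebe's theorem, $|G'(0)|\ge\eps^C$ is then likely.

Let $F:\HH\to D$ be conformal, taking $[-\infty,0]$ to $\alpha$ and $[1,a]$ to $\beta$. Then $a\le\eps^{-C}$. For $0\le k\le\log_2a$, the point $z_k=F(2^k\mathrm i)$ is at hyperbolic distance $O(\log(1/\eps))$ from $G(0)$. Hence $d_k=\dist(z_k,\partial D)\ge\eps^C$.

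By \cite[Corollary 4.18]{Pom}, there are hyperbolic rays of Euclidean length at most $Cd_k$ from $z_k$ to $F(2^k[\frac13,\frac23])$ and to $F(2^k[3,4])$. They form a crosscut $\Gamma_k$ separating $\alpha$ from $\beta_k=F([2^k,2^{k+1}])$. By Beurling's estimate, a connected subset of $\overline D$ meeting both $\Gamma_k$ and $\beta_k$ has diameter more than $2cd_k$.

Let $\delta_k(z)$ be the infimum of the diameters of connected subsets of $\overline D$ that contain $z$ and meet $\Gamma_k$. Set $u_k=0$ on the $\alpha$ side of $\Gamma_k$, and $u_k=\min(1,\delta_k/(cd_k))$ on the other side. Then $u_k=1$ on every connected set of diameter at most $cd_k$ that meets $\beta_k$. For connected $K\subset\overline D$,
\begin{equation}\label{eq:osc}
\osc(u_k;K)\le\min\big(1,C\diam(K)/d_k\big)\,\one_{\{K\cap B(z_k,Cd_k)\ne\emptyset\}}.
\end{equation}
Let $u=\max_ku_k$, extended by zero to the other beads. It vanishes on the left boundary of the future.

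\emph{A function on faces.} Let $g=u\circ\eta$ on $[0,\infty)$, and let $g=0$ on the earlier letters of $H$. On a triangle, let $\chi$ be the value of $g$ at its letter. If the last letter of $\omega_x$ is at time $s\in[0,\eps]$, let $\chi(e_x)=u(\mathsf p(-\min_{[0,s]}R))$. On the remaining outer faces let $\chi=0$.

The bound on $\Delta_{[-1,1]}$ gives the required values on outer faces, and $\chi$ vanishes on triangles outside $\Lambda_{m\eps^{-2}}$. For the inner block, take $y=\eps^{C_1}$ with $C_1$ large. By Lemma~\ref{lem:basic}(iii), it is likely that $\diam K_y\le c\min_kd_k$, and then $u=1$ on $K_y$. If $m\ge y^{-2}$, the letters of $\Lambda_{y\sqrt n/2}$ lie in $J(y)$. Otherwise the inner block in the statement is empty, once $C$ is large.

\emph{The energy.} Take a link $\lambda$ with both ends in $[0,1]$. The function $g$ has equal values at the ends of each gap in the trace. So it changes across $\lambda$ by at most
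\[
\sum_{I\in\cC(\lambda),\ I\subset[0,1]}\osc(g;I).
\]
Next take a $\lc$ at time $s\in[0,\eps]$ that has no $\la$-match in $[0,s]$. In $T$ it is matched to a negative time, and the trace of that link leads back from $s$ to the minimum of $L$ on $[0,s]$. There $g=0$, so the same sum bounds $g(s)$. If it has no $\lb$-match in $[0,s]$, the trace leads to the minimum of $R$, and the sum bounds $|g(s)-\chi(e_x)|$. The link across time $0$ is handled by $g(0)=0$.

By (L1), the two sides of each edge of $H$ are compared through boundedly many such links, and each link is used boundedly often. With $X_I=\sum_jX_{I,j}$, the energy of $\chi$ is therefore at most
\[
C\sum_k\sum_IX_I\,\osc\big(u_k;\eta(I)\big)^2 .
\]
Apply \eqref{eq:osc}, and let $B_k=B(z_k,(C+1)d_k)$. A cell with $D_I\le d_k$ contributes at most $Cd_k^{-2}\int_{\eta(I)\cap B_k}Y$. It is likely, by Lemma~\ref{lem:basic}(i), that every larger cell that contributes contains a disc of radius $\eps^\zeta d_k$ in $B_k$. So the $k$th sum is at most
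\[
C\eps^{-2\zeta}d_k^{-2}\int_{B_k}Y\le C\eps^{-2\zeta}d_k^{-2/p}\|Y\|_p\le C\eps^{-2\zeta-C/p}.
\]
There are $O(\log(1/\eps))$ values of $k$. Taking $\zeta$ small and $p$ large, depending on $A_1$, makes the total at most $Ct$.
\end{proof}

\begin{prop}\label{prop:glue}
There are variables $\xi_j$ with $\sup_j\|\xi_j\|_p<\infty$ for every $p$, and a finite variable $\xi_*$, such that for $i\le j\le l$,
\begin{gather}
0\le V(i,l)-V(i,j)-V(j,l)\le\xi_j,\qquad V(j,j+1)\le\xi_j,\label{eq:add}\\
\Res\big(\rho\leftrightarrow\{v_x:x\ge2^j\}\big)\le V(0,j)+\xi_j+\xi_*.\label{eq:bdy}
\end{gather}
\end{prop}

\begin{proof}
Fix $A$ and $t$. Let $m=2^j$, and let $M$ be a power of two of order $t^{C'}$, with $C'$ large. By Lemma~\ref{lem:range}, except with probability $O(t^{-A})$, edges with a letter in $\Lambda_{m/M}$ have all their letters in $\Lambda_m$, and edges with a letter in $\Lambda_m$ have all their letters in $\Lambda_{mM}$.

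Let $\chi_1$ be the function of Proposition~\ref{prop:cut} at scale $m/M^2$, or $0$ if this scale is less than $1$. It vanishes on both sides of each edge with a letter outside $\Lambda_m$. Let $1-\chi_2$ be the function at scale $mM^2$. Then $\chi_2$ vanishes on both sides of each edge with a letter in $\Lambda_m$.

The word of $H$ is stationary under shifts of $x$. Translates of Proposition~\ref{prop:cut} give, for each $a=2^k$, a function equal to $1$ on $e_x$ for $a\le x\le2a$, and to $0$ on $e_x$ for $x<0$. Let $\chi_3$ be the maximum of $O(\log t)$ of these, and of the indicators of $e_0,e_1,e_2$. We choose them so that $\chi_3(e_x)=1$ for every $x\ge0$ with $\chi_1(e_x)<1$ and $x\le2mM^2$. Except with probability $O(t^{-A}\log t)$, the three functions have total energy at most $Ct\log t$.

Let $\psi_1$ and $\psi_2$ be optimal in \eqref{eq:stream} for $V(i,j)$ and $V(j,l)$, and put
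\[
\psi=\max(\psi_1\wedge\chi_1,\ \psi_2\wedge\chi_2,\ \chi_3).
\]
Then $\psi(e_x)=\one_{\{x\ge0\}}$. On each edge, the squared gradient of a maximum or minimum is at most the sum of the squared gradients. Within $\cA(i,l)$, the function $\psi_1\wedge\chi_1$ varies only on $\cA(i,j)$, and $\psi_2\wedge\chi_2$ only on $\cA(j,l)$. Hence $V(i,l)\le V(i,j)+V(j,l)+Ct\log t$, for all $i$ and $l$ at once.

The function $\chi_3$, reset to $1$ on all $e_x$ with $x\ge0$, bounds $V(j,j+1)$. For $i=0$, the function $\max(\psi_1\wedge\chi_1,\chi_3)$ gives a finitely supported unit flow from $\rho$ to $\{v_x:x\ge2^j\}$. This proves \eqref{eq:bdy}, with $\xi_*$ the number of edges having a letter in $\Lambda_1$. Since $A$ is arbitrary, the errors have all moments.
\end{proof}

\subsection{One long annulus}

\begin{prop}\label{prop:one}
Let $\lambda=\ell\log2$. As $i\to\infty$ and then $\ell\to\infty$, the law of
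\[
\frac{\pi\sigma V(i,i+\ell)-3\lambda}{\sqrt\lambda}
\]
approaches $\cN(0,36)$. That is, the upper limit in $i$ of the Prokhorov distance tends to zero with $\ell$.
\end{prop}

\begin{proof}
Fix $\eps>0$. Choose a power of two $b$ so small that $\overline D\subset O$ with probability $1-\eps$. Let $F:\HH\to D$ be conformal, with $F(0)=\mathsf p(b)$ and $F(\infty)$ on the left boundary. Almost surely the future visits $\mathsf p(b)$ only at time $\tau_b$, by (Q1). So for small $y$, $F^{-1}(K_y)$ is a compact neighbourhood of $0$ in $\overline\HH$. Let $r_-(y)$ and $r_+(y)$ be its inner and outer radii about $0$.

\emph{The radii.} Let $x(y)=|F^{-1}(\mathsf p(b+y))|$. We claim that $\log r_\pm(y)=\log x(y)+O_\P(1)$ as $y\to0$. Let $D_y$ be the bead containing $\mathsf p(b)$ in the future of time $\tau_{b-My}$. Let $F_y:\HH\to D_y$ take $(-1,1)$ to its right boundary and $0$ to $\mathsf p(b)$. By (Q2) and scaling, the joint law of $F_y^{-1}(K_y)$ and $F_y^{-1}(\mathsf p(b+y))$ does not depend on $y$. For large $M$, with high probability, $K_y$ lies in $\overline{D_y}$ and misses its left boundary. By reflection, $F^{-1}\circ F_y$ is univalent off the real rays $|x|\ge1$. Koebe's distortion theorem gives the claim.

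By (Q4c), at a typical boundary point the logarithm of the quantum length of $[0,e^{-t}]$ is asymptotically Gaussian, with mean $-t/3$ and variance $\gamma^2t/2=4t/3$. Such a Brownian limit theorem is preserved under absolutely continuous changes of measure. It applies to $\mathsf p(b)$ if $b$ is first made uniform in an interval, and then to fixed $b$ by scaling. Inverting the monotone length function gives
\begin{equation}\label{eq:xy}
\frac{\log(1/x(y))-3\log(1/y)}{\sqrt{\log(1/y)}}\xrightarrow[y\to0]{(d)}\cN(0,36).
\end{equation}

\emph{The resistance.} Fix a power of two $y\ll b$. Let $y'=2^{-\ell}y$ and $n=(2^{i+\ell}/y)^2$, and use the coupling of Theorem~\ref{thm:hom} along a subsequence. The time intervals of $\Lambda_{2^{i+\ell}}$ and $\Lambda_{2^i}$ converge to $J(y)$ and $J(y')$. For $y$ small, with probability $1-\eps$, we have $K_y\subset\overline D$ and $r_+(y)<\infty$. By Lemma~\ref{lem:range}, with probability $1-\eps$ all letters within six links of $\Lambda_{2^{i+\ell}}$ lie in one bead of the word after time $0$. That bead is common to $H$ and $T$. On these events we show that
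\begin{equation}\label{eq:sand}
\log\frac{r_-(y)}{r_+(y')}-o(1)\le\pi\sigma V(i,i+\ell)\le\log\frac{r_+(y)}{r_-(y')}+o(1).
\end{equation}

For the lower bound, take the function on $\HH$ that is linear in $\log|z|$ between radii slightly above $r_+(y')$ and slightly below $r_-(y)$, with value $1$ inside and $0$ outside. Its energy is $\pi$ divided by the logarithm of the ratio of the radii. Transport it to $D$. It can be approximated uniformly on $\overline D$ by smooth functions on $\mathbb C$, with an arbitrarily small increase of the energy in $D$. For this, use the Riemann maps of Jordan domains decreasing to $\overline D$, and Rad\'o's theorem \cite[Theorem 2.11]{Pom}.

Apply Theorem~\ref{thm:hom}(ii). By (i), source vertices are placed near $K_{y'}$. Sink vertices on edges of the annulus have a positive letter outside the outer block. So they are placed near the complement in $\overline D$ of the image of the half disc of radius $r_-(y)$. After a small truncation and rescaling, $f_n$ is $1$ on the source and $0$ on the sink. The Dirichlet principle gives the lower bound.

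For the upper bound, let $f_n$ be the voltage, equal to $1$ on the source and $0$ on the sink. Its energy is $1/V(i,i+\ell)$, which we may assume bounded. Regard it as a function on the vertices of $T$ placed in compact subsets of $D$, equal to zero at those not inside the outer block. It is harmonic off the source and sink. By (L2), the source is connected, with diameter bounded below, and all components of the sink are infinite. So the maximum and minimum principles hold in small squares.

By (iv), a subsequence converges on $D$ to some $u$. In $\HH$, this function is $1$ for $|z|<r_-(y')$ and $0$ for $|z|>r_+(y)$. Its energy is at least $\pi/\log(r_+(y)/r_-(y'))$, and (iii) gives the upper bound in \eqref{eq:sand}.

Now let $\ell\to\infty$ with $y$ fixed. By the claim on the radii, both sides of \eqref{eq:sand} equal $\log(1/x(y'))+O_\P(1)$. Apply \eqref{eq:xy}, and let $\eps\to0$.
\end{proof}

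\section{Resistance via the blocks}\label{sec:proof}

Put $a=3\log2/(\pi\sigma)$ and $s^2=36\log2/(\pi\sigma)^2$. Write $\bar X=X-\E X$.

\begin{prop}\label{prop:V}
As $k\to\infty$, $\E V(0,k)\sim ak$ and $V(0,k)/k\to a$ almost surely. Moreover $\bar V(0,k)/\sqrt k$ converges in law to $\cN(0,s^2)$.
\end{prop}

\begin{proof}
Let $I_1,\dots,I_q$ be intervals of scales with disjoint interiors, and let $U_d$ be a function of the $V(i,j)$ with $i,j\in I_d$. By Lemma~\ref{lem:mix}, the sequence $(U_d)$ is exponentially $\alpha$-mixing. The moment inequality for such sequences \cite[Section 1.4]{Dou} gives
\begin{equation}\label{eq:ros}
\Big\|\sum_d\bar U_d\Big\|_4\le C\sqrt q\,\max_d\|U_d\|_8 .
\end{equation}
Let $i_0<\dots<i_q$, and put $\mathrm{Err}=V(i_0,i_q)-\sum_dV(i_{d-1},i_d)$. Split the list of indices in half repeatedly. This writes $\mathrm{Err}$ as a sum of the errors in \eqref{eq:add}. At depth $d$ there are at most $2^d$ of them, on disjoint intervals. By \eqref{eq:ros},
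\begin{equation}\label{eq:err}
\|\mathrm{Err}\|_4\le Cq,\qquad\|\overline{\mathrm{Err}}\|_4\le C\sqrt q .
\end{equation}
Taking unit steps and using \eqref{eq:ros} once more gives
\begin{equation}\label{eq:four}
\|\bar V(i,j)\|_4\le C\sqrt{j-i}.
\end{equation}

This supplies the uniform integrability needed in Proposition~\ref{prop:one}. So, as $i\to\infty$ and then $\ell\to\infty$,
\[
\E V(i,i+\ell)=a\ell+o(\sqrt\ell),\qquad\Var V(i,i+\ell)=(s^2+o(1))\ell .
\]
Cut $[0,k]$ into pieces of length $\ell$. By \eqref{eq:err}, $\E V(0,k)\sim ak$. The almost sure limit follows from \eqref{eq:four} and Borel--Cantelli.

Next cut $[i,i+k]$ into $q$ pieces of length $\ell$, separated by gaps of length $g=\lfloor\ell^{1/4}\rfloor$. By \eqref{eq:ros} and \eqref{eq:err}, the gaps and the errors together have standard deviation at most $Cg\sqrt q$. By Lemma~\ref{lem:mix} and \eqref{eq:four}, the covariances between distinct pieces sum to at most $Cq\ell2^{-cg}$. Letting $k\to\infty$ and then $\ell\to\infty$ shows that $\Var V(i,i+k)\sim s^2k$, uniformly in $i$.

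Finally cut $[0,k]$ into pieces of length about $k^{2/3}$, separated by gaps of length about $k^{1/10}$. The gaps and errors are $O(k^{1/3+1/10})=o(\sqrt k)$ in $L^2$. By Lemma~\ref{lem:mix}, the characteristic function of the sum over the pieces factorizes, up to an error tending to zero. Lyapunov's condition holds by \eqref{eq:four}. This proves the central limit theorem.
\end{proof}

It remains to compare blocks with balls. We first strengthen the tightness of diameters to a tail bound.

\begin{lemma}\label{lem:radius}
The probability that $B_p$ has a vertex at distance more than $\sqrt{\lambda p}$ from a given boundary vertex is at most $C\lambda^{-5/2}$.
\end{lemma}

\begin{proof}
Peel $B_p$ at edges incident to vertices within distance $M\sqrt p$ of the given one, without filling holes, until no such edge is left. The remaining holes are independent Boltzmann triangulations, of perimeters $p_i$. Each has a boundary vertex at distance at most $M\sqrt p+1$. There are no holes unless the event $E=\{\diam B_p\ge M\sqrt p\}$ occurs. By \eqref{eq:vol}, H\"older's inequality and tightness, for $M$ large and all $p$,
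\[
\E\sum_ip_i^{5/2}\le C\,\E\big[(\#B_p)^{5/4};E\big]\le\tfrac12p^{5/2}.
\]
Repeat in every hole. In generation $g$, the sum of the $5/2$ powers of the perimeters has mean at most $2^{-g}p^{5/2}$. So, except with probability $C\lambda^{-5/2}$, for every $g$ all perimeters in generation $g$ are at most $\lambda p2^{-g/5}$. Summing the distances travelled in successive generations gives $C\sqrt{\lambda p}$.
\end{proof}

\begin{lemma}\label{lem:metric}
For $r\ge1$ and $\lambda\ge2$, with probability at least $1-C\lambda^{-c}$, all vertices inside $\Lambda_{r^2/\lambda}$ are at distance less than $r$ from $\rho$, and all $v_x$ with $x\ge\lambda r^2$ are at distance more than $r$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:range}, with the required probability $\Lambda_{r^2/\lambda}$ lies in a bead of perimeter at most $r^2/\sqrt\lambda$, with $\rho$ on its boundary. Lemma~\ref{lem:radius} gives the first claim.

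For the second we peel $H$ by layers. Start by marking $\rho$. In each stage, peel the edge to the left of the leftmost remaining marked vertex, until all marked vertices are swallowed. Then mark the explored vertices on the new boundary. After $r$ stages, the ball of radius $r$ has been explored.

Consider a stage that starts with $\ell$ marked vertices and lasts $\tau$ steps. Let $S'_t$ be the number of edges swallowed on the right in $t$ steps. Let $S_t$ be the number of new vertices minus the number of edges swallowed on the left. Both walks have drift $1/3$, and $\tau$ is the first time that $S'_t\ge\ell$. Put $O'=S'_\tau-\ell$ and $O''=-\min_{t\le\tau}S_t$. The stage uses $O'+O''+2$ further edges of the original boundary, and ends with $S_\tau+O''+2$ marked vertices.

A step from distance $j$ overshoots by $O((1+j)^{-1/2})$ in expectation. Each of $S'$ and $S-\min S$ spends bounded expected time at any level, and $\E\tau\le C\ell$. Hence $\E O'+\E O''\le C\sqrt\ell$. By Wald's identity, $\E S_\tau=\ell+\E O'$. So the number $\ell_r$ of marked vertices after $r$ stages satisfies $\E\ell_{r+1}\le\E\ell_r+C\sqrt{\E\ell_r}$, and $\E\ell_r\le Cr^2$. The number of original boundary edges used in $r$ stages then has mean at most $Cr^2$. Markov's inequality finishes the proof.
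\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sR_r^\bullet$ be the resistance from $\rho$ to the complement of the hull. Put $k_-=\lfloor\log_2(r^2/\lambda)\rfloor$ and $k_+=\lceil\log_2(\lambda r^2)\rceil$. On the event of Lemma~\ref{lem:metric}, the vertices at distance $r$ are in the sink of $V(0,k_-)$. The vertices $v_x$ with $x\ge2^{k_+}$ are outside the hull, since they are joined to infinity along the boundary. By \eqref{eq:bdy},
\begin{equation}\label{eq:final}
V(0,k_-)\le\sR_r\le\sR_r^\bullet\le V(0,k_+)+\xi_{k_+}+\xi_* .
\end{equation}

For (a), take $\lambda=r^\eps$, with $r$ a power of two. By Borel--Cantelli, \eqref{eq:final} holds for all large such $r$, and $\xi_k=o(k)$ almost surely. Proposition~\ref{prop:V} and monotonicity in $r$ show that both resistances are asymptotic to $2a\log_2r=\kappa\log r$.

For (b), take $\lambda=\log r$ and $k=\lfloor2\log_2r\rfloor$, and let $m_r=\E V(0,k)$. By \eqref{eq:add}, $V(0,k_+)-V(0,k_-)$ has mean $O(\log\log r)$. So both resistances differ from $V(0,k)$ by $o(\sqrt{\log r})$ in probability. Proposition~\ref{prop:V} gives a Gaussian limit, with
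\[
s^2k\sim\frac{72}{\pi^2\sigma^2}\log r=2\kappa^2\log r.\qedhere
\]
\end{proof}

\section{Extensions}\label{sec:ext}

None of the statements in this section is proved here.

\paragraph{The centring.}
We expect that $m_r=\kappa\log r+o(\sqrt{\log r})$. This would need a rate of convergence in Theorem~\ref{thm:hom}, which our compactness argument does not give.

\paragraph{The conductivity.}
The bound $\sigma\ge\sqrt3$ is the value for the triangular lattice. It should be strict, and we have no candidate for the value of $\sigma$.

\paragraph{The full plane.}
In the UIPT, the same continuum computation predicts a resistance asymptotic to $\frac12\kappa\log r$, with variance $\frac14\kappa^2\log r$. What is missing is an analogue of Proposition~\ref{prop:glue}, whose proof uses the two sides of the boundary.

\end{document}
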